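# The geometric Langlands equivalence for GL_r with generic tame or wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the moduli space of rank $r$ connections with fixed generic formal type on a smooth projective complex curve. We prove that the derived category of quasi-coherent sheaves on $M$ is equivalent to the derived category of twisted D-modules on each component of the stack of parabolic bundles. The kernel is a flat family of Hecke eigensheaves. The rank, the genus, and the number and orders of the poles are arbitrary. As an application, $H^\bullet(M,\mathcal O)=\mathbb C$.

## 1. Introduction

Matsumoto [Ma] describes the moduli space of rank three connections on $\mathbb P^1$ with three poles and compares it with the moduli space of parabolic bundles. He finds that the birational description available in rank two breaks down. The geometric Langlands program predicts a relation between the two spaces that should hold in every rank, namely a Fourier transform. We prove this prediction for generic local data.

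### 1.1. The theorem

Let $X$ be a smooth projective connected complex curve of genus $g$, with canonical bundle $\omega$. Let $D$ be an effective divisor of degree $m\ge1$, possibly non-reduced, and let $X^\circ=X\setminus D$. Fix points $t_1\in D$ and $x_0\in X^\circ$. For $r\geq2$ put
$$\delta=2g-2+m,\qquad N=r(g-1)+1+\delta\tbinom r2 .$$
We assume $N\ge1$, so $\delta>0$. This excludes only cases on $\mathbb P^1$ where the moduli space is empty or a point.

A *formal type* is a tuple $\nu=(\nu_1,\dots,\nu_r)$ of polar parts $\nu_j\in H^0(\omega(D)|_D)$ whose residues add up to $0$. A *partial sum* of $\nu$ is a number
$$\sum_{t\in D}\ \sum_{j\in I_t}\operatorname{res}_t\nu_j ,$$
where the sets $I_t$ have a common size strictly between $0$ and $r$. The *resonance numbers* are the partial sums together with the numbers $\operatorname{res}_t(\nu_i-\nu_j)$, $i\ne j$, at simple points $t$ of $D$.

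We call $\nu$ **generic** if no resonance number is an integer and each $\nu_i-\nu_j$ with $i\neq j$ generates $\omega(D)|_D$. In rank two these are the hypotheses of [AF]. We call $\nu$ *very generic* if, in addition, all resonance numbers are transcendental.

**The spectral side.** Let $M$ be the moduli space of rank $r$ connections $\nabla:E\to E\otimes\omega(D)$ such that the $\mathcal O_D$-linear map $\nabla|_D$ has characteristic polynomial $\prod_j(\xi-\nu_j)$. Let $\mathcal E$ be the universal connection on $M\times X^\circ$.

**The automorphic side.** A *parabolic bundle* is a rank $r$ bundle with a chain
$$V=V_0\supset V_1\supset\dots\supset V_r=V(-D)$$
whose quotients $\operatorname{gr}_jV=V_{j-1}/V_j$ are invertible $\mathcal O_D$-modules. Let $\mathcal B=\bigsqcup_d\mathcal B^d$ be the stack of parabolic bundles, graded by degree, with scalars removed by trivializing $(\operatorname{gr}_1V)_{t_1}$. It is smooth of dimension $N$.

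The modules $\operatorname{gr}_jV$ define a torsor on $\mathcal B$ under $G=(\mathcal O_D^\times)^r/\mathbb G_m$. The residue pairing makes $\nu$ a character of $\operatorname{Lie}G$. A *$\nu$-twisted D-module* is a quasi-coherent sheaf with a flat connection $\nabla_s$ for each local section $s$ of the torsor, such that
$$\nabla_{hs}=\nabla_s+\langle\nu,h^{-1}dh\rangle .$$
We usually just say *module*. The derived category $\mathrm D_\nu(\mathcal B^d)$ is defined by smooth descent. We write $f^*$ for $\mathcal O$-module pullback and $f_+$ for D-module direct image.

Let $\mathcal K$ classify inclusions $V'\subset V$ of colength one at a point $x\in X^\circ$. Let $u$ and $v$ send such an inclusion to $V'$ and $V$. The Hecke functors are
$$\mathsf H=(x,u)_+v^*,\qquad \mathsf H'=(x,v)_+u^* .$$

**Theorem 1.1.** *Let $\nu$ be generic. For $d\in\mathbb Z$ there are coherent $\mathcal O_M\boxtimes\mathcal D_\nu$-modules $P_d$ on $M\times\mathcal B^d$, flat over $M$ with holonomic fibres, with the following properties.*

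1. *The functor*
$$\Phi_d:\mathrm D_{qc}(M)\to \mathrm D_\nu(\mathcal B^d),\qquad F\mapsto R\Gamma(M,F\otimes P_d),$$
*is an equivalence. It identifies the bounded coherent subcategories.*
2. *There are isomorphisms $\mathsf H(P_{d+1})\cong\mathcal E\boxtimes_MP_d$.*

The stack of connections is $M\times B\mathbb G_m$, so its derived category is a product of copies of $\mathrm D_{qc}(M)$ indexed by $d$. The theorem therefore identifies it with $\mathrm D_\nu(\mathcal B)$.

**Corollary 1.2.** *Let $\nu$ be generic. Every $E\in M$ has a nonzero holonomic Hecke eigensheaf. Moreover $H^0(M,\mathcal O)=\mathbb C$ and $H^i(M,\mathcal O)=0$ for $i>0$.*

We do not treat non-generic types or other groups. Hecke compatibility means statement 2; we do not construct higher coherence data over the Ran space.

### 1.2. Earlier results

Arinkin [Ar1] proved the equivalence in rank two on $\mathbb P^1$ with four simple poles. Arinkin and Fedorov [AF] extended it to non-reduced divisors of degree four. Rains [Ra] obtained related equivalences for two-dimensional moduli spaces, in terms of noncommutative surfaces. For rank two and five poles, Matsubara [Mb] proves orthogonality over a dense open set and leaves the equivalence as a conjecture. He also presents Arinkin's computation of $H^\bullet(M,\mathcal O)$ in that case, under an additional hypothesis.

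The unramified conjecture is proved in [GR]. For tame ramification, Færgeman [Fa] constructs eigensheaves and, conditionally, a spectral action, and Nam [Na] proves a local equivalence at Iwahori level. In characteristic $p$ there are equivalences over open parts of the Hitchin base [BB, Gr, Ne, Sh]. Bezrukavnikov and Travkin [BT] used characteristic $p$ to recover the eigensheaves of opers in characteristic zero.

To my knowledge, Theorem 1.1 was not known in any case with $\dim M>2$.

### 1.3. Method

For very generic $\nu$, all spectral curves that arise modulo $p$ are integral. We first build one eigensheaf, for the generic logarithmic connection, by a variant of the averaging construction of Drinfeld, Laumon and [FGV] (§5). We then take its reflexive extension over a family of moduli spaces in which the poles collide. Modulo $p$ this extension must be Arinkin's Poincaré sheaf (§6).

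To return to characteristic zero we need a cleanness theorem for the diagonal of $\mathcal B$ (§3). It reduces the equivalence to finitely many statements about coherent modules. These hold on a Zariski open set of residues, and integer translation then reaches every generic $\nu$ (§7).

## 2. Preliminaries

We use the following fact [Nm]. On a noetherian scheme the residue fields generate $\mathrm D_{qc}$, and a complex whose derived fibres all vanish is zero.

The maps $(x,u)$ and $(x,v)$ are $\mathbb P^{r-1}$-bundles. Hence, for a connection $U$ on $X^\circ$,
$$R\mathrm{Hom}(U\boxtimes F_1,\mathsf HF_2)\cong R\mathrm{Hom}(\mathsf H'F_1,U^\vee\boxtimes F_2).\tag{2.1}$$

### 2.1. Connections

Let $\nu$ be generic. On the formal disc at $t\in D$, a connection in $M$ is canonically a sum of lines with polar parts $\nu_j$. This also holds in families. By the residue formula, $\deg E=0$ and $E|_{X^\circ}$ is irreducible. The formal decomposition also shows that $E|_{X^\circ}$ determines $E$.

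The scheme $M$ is closed in Simpson's moduli space of stable modules [Si], so it is quasi-projective. Trivializing the first line at $t_1$ gives the universal family. It is smooth: the obstruction space is dual to $\operatorname{End}(E,\nabla)=\mathbb C$ and is detected by the trace, while the determinant is unobstructed by the residue theorem. The same statements hold when $(D,\nu)$ varies.

**Integer shifts.** Add integers $b_{t,j}$ with sum zero to the residues. Rescaling the formal lines identifies the two spaces $M$, and their universal connections up to a line bundle on $M$. The $b_{t,j}$ also define a character of $G$. Tensoring with the associated line bundle identifies the two categories of modules, compatibly with $\mathsf H$. So *Theorem 1.1 is invariant under integer shifts*.

Let $\mathfrak T$ be the affine space of formal types differing from $\nu$ only in their residues. The integer shifts of $\nu$ are Zariski dense in $\mathfrak T$.

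### 2.2. Spectral curves

Work over an algebraically closed field of characteristic $0$ or $p>r$. Call a formal type $\tau$ *admissible* if each $\tau_i-\tau_j$ with $i\ne j$ generates $\omega(D)|_D$ and no partial sum vanishes.

By Serre duality, the twisted cotangent stack $\mathcal H=T^*_\tau\mathcal B$ classifies parabolic Higgs fields $\phi:V\to V\otimes\omega(D)$ acting on $\operatorname{gr}_jV$ by $\tau_j$. Their possible characteristic polynomials form an affine space $A$, a torsor under the $N$-dimensional space $\bigoplus_{i=1}^r H^0(\omega(D)^i(-D))$.

Let $\mathcal C\to A$ be the family of spectral curves $\varpi:C_a\to X$. They have arithmetic genus $N$. They are étale over $D$, hence reduced, and they contain disjoint lifts $D_1,\dots,D_r$ of $D$.

Every $C_a$ is **integral**. Indeed, the trace of a proper component would be a section of $\omega(D)$ whose total residue is a partial sum. In characteristic zero the general $C_a$ is smooth by Bertini's theorem, because the family cuts out the canonical system on each member, and that system has no base points.

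By [BNR], each component of $\mathcal H$ is the relative compactified Jacobian $\bar J\to A$. A rank one torsion-free sheaf $L$ corresponds to the chain $V_j=\varpi_*L(-D_1-\dots-D_j)$. The map $\bar J\to A$ is flat and projective, and its fibres are integral local complete intersections of dimension $N$ [AIK].

### 2.3. A finite part of the stack

Let $\nu$ be generic, in characteristic zero. Call $V\in\mathcal B$ *relevant* if it lies in the image of $T^*_\nu\mathcal B$. Equivalently, $\nu$ vanishes on $\operatorname{Lie}\operatorname{Aut}V$.

A proper direct summand of $V$ gives a subgroup $\mathbb G_m\subset\operatorname{Aut}V$ on which $\nu$ is a partial sum. If $V$ is indecomposable, then $\operatorname{Aut}V$ is unipotent. So relevant points have unipotent stabilizers. The stabilizer of an irrelevant point contains a $\mathbb G_m$ or $\mathbb G_a$ on which $d+\langle\nu,h^{-1}dh\rangle$ is a nontrivial connection. Every twisted module has zero fibre at such a point.

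A relevant bundle carries a Higgs field without invariant subbundles. It therefore lies in the quasi-compact open substack $\mathcal U\subset\mathcal B^d$ where the extreme Harder–Narasimhan slopes differ by at most $(r-1)\delta$. So restriction
$$\mathrm D_\nu(\mathcal B^d)\to\mathrm D_\nu(\mathcal U)$$
is an equivalence preserving coherence, also with parameters. Whenever we spread out a module on $\mathcal B^d$, we do so on a sufficiently large quasi-compact open substack.

Choose a smooth surjection $\pi:Y\to\mathcal U$ with $Y$ affine and with geometrically irreducible fibres. A Quot presentation and Jouanolou's trick provide one. Put $n=\dim Y$ and $\mathbf D=\Gamma(Y,\mathcal D_\nu)$. The right adjoint of $\pi^*$ is $\pi_*=\pi_+[N-n]$. It is *continuous*, meaning that it commutes with direct sums.

**Lemma 2.1.** *The identity functor of $\mathrm D_\nu(\mathcal U)$ is a finite extension of direct summands of functors $\pi_*\circ B$ with $B$ continuous. Consequently the compact objects are the bounded coherent complexes.*

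*Proof.* Stratify $\mathcal U$ by smooth irreducible substacks $\mathcal S$, each entirely relevant or entirely irrelevant. We may assume that each relevant $\mathcal S$ is a gerbe over a smooth variety, and that a finite étale cover $S'$ of this variety lifts to $Y$. The map $q:S'\to\mathcal S$ is a torsor under a unipotent group followed by a finite étale cover. Hence the identity is a summand of $q_*q^*$.

The filtration by supports gives the first claim. It follows that an object $F$ is compact if $\pi^*F$ is. The converse holds because $\pi_*$ is continuous. ∎

## 3. The diagonal is clean

Let $Z=Y\times_{\mathcal U}Y$, with its map $\Delta:Z\to Y\times Y$. The twist $(\nu,-\nu)$ is trivialized on $Z$. After a change of side in the second variable, the kernel of $\pi^*\pi_*$ is
$$\pi^*\pi_*\mathbf D=\Delta_+\mathcal O_Z[N-n].\tag{3.1}$$
Let $\mathcal O'$ be the localization of $\mathcal O(\mathfrak T)$ at all integer translates of the resonance numbers.

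**Proposition 3.1.**

*(a) For the universal formal type over $\mathcal O'$, the complex $\Delta_+\mathcal O_Z$ is bounded and coherent.*

*(b) For a generic $\nu$ over an algebraically closed field of characteristic zero, $\Delta_+\mathcal O_Z$ is a simple holonomic module in degree $0$.*

*Proof.* **Step 1: compactification.** Following Drinfeld, consider triples $(y,y',[f])$, where $f:V_y\to V_{y'}$ is a nonzero parabolic map, taken up to scalar. Restricting $f$ to a large neighbourhood of $x_0$ embeds this scheme in a projective bundle $\mathbb P$ over $Y\times Y$. Its open part where $\det f_{x_0}\ne0$ is $Z$. Let $\bar Z$ be the reduced closure of $Z$, and let $\partial$ be the divisor $\det f_{x_0}=0$.

Use right modules. Let $\mathcal N$ be the direct image of $\omega_Z$ on $\mathbb P$. Let $\mathcal N_a\subset\mathcal N$ be the coherent submodule generated by the dualizing sheaf $\omega_{\bar Z}(a\partial)$. In both settings we will prove
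$$\mathcal N_a=\mathcal N\quad\text{for every }a\in\mathbb Z.\tag{3.2}$$

These constructions commute with smooth pullback. So $\mathcal N/\mathcal N_a$ comes from a twisted module $\mathcal Q$ on the stack $\mathcal Z$ of all maps $f:V\to V'$ between parabolic bundles of equal degree. In $\mathcal Z$ we do not remove scalars. We must show that the fibre of $\mathcal Q$ vanishes at each geometric point where $K_f=\ker f$ has rank strictly between $0$ and $r$.

**Step 2: $\mathcal Q$ depends only on the complex $[V\to V']$.** Parabolic bundles are the locally free rank one modules over the sheaf $\Gamma$ of parabolic endomorphisms of a fixed one. Let $\mathcal R$ classify two points of $\mathcal Z$ together with an isomorphism between the corresponding complexes in the derived category of $\Gamma$-modules. It is algebraic, being open in the Picard stack attached to a perfect complex of amplitude $[-1,2]$ on $\mathcal Z\times\mathcal Z$.

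Both projections $\mathcal R\to\mathcal Z$ are smooth. To see this, take a triangle $W\to V\to V'$ and a lift of the perfect complex $W$ across a small extension of Artin rings. Lift $V$ arbitrarily. The obstruction to lifting $W\to V$ lies in $\operatorname{Ext}^1(W,V)$. Changing the lift of $V$ changes it through the map
$$\operatorname{Ext}^1(V,V)\to\operatorname{Ext}^1(W,V).$$
This map is onto, since $\operatorname{Ext}^2(V',V)=0$. So $W\to V$ lifts for a suitable lift of $V$, and its cone lifts $V'$.

The twisting torsor is formed from the determinants of the complexes $\operatorname{gr}_j[V\to V']$. This torsor, its trivialization on the acyclic locus, and the divisor $\partial$ are invariant under quasi-isomorphism. Hence the two pullbacks of $\mathcal Q$ to $\mathcal R$ are isomorphic.

Now let $\mathbb G_m$ or $\mathbb G_a$ act on $W=[V\to V']$. This gives a map from the group to $\mathcal R$ whose two projections are constant. If $\nu$ defines a nontrivial connection on the group, the isomorphism of pullbacks forces the fibre of $\mathcal Q$ to vanish. For $\epsilon\in\operatorname{End}W$ put
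$$\nu(\epsilon)=\sum_j\operatorname{res}\bigl(\nu_j\operatorname{str}(\operatorname{gr}_j\epsilon)\bigr),$$
where $\operatorname{str}$ is the supertrace. It suffices to find an idempotent $\epsilon$ with $\nu(\epsilon)\notin\mathbb Z$, or a nilpotent $\epsilon$ with $\nu(\epsilon)\ne0$.

**Step 3: finding $\epsilon$.** Since $X$ is a curve, the map $\operatorname{End}W\to H^0(X,\mathcal Ext^0(W,W))$ is onto with nilpotent kernel. So we may construct $\epsilon$ locally, up to homotopy.

A local parabolic endomorphism $e$ of $V$ with image in $K_f$ gives a chain map $(e,0)$. If also $e(K_f)=0$, this chain map is locally null-homotopic away from $D$ and from the torsion of $\operatorname{coker}f$.

Suppose first that near every $t\in D$ there is a parabolic projector onto $K_f$. Away from $D$ such projectors always exist. Choose a cover whose overlaps avoid the finitely many exceptional points. The local projectors then glue up to homotopy, and we obtain an idempotent $\epsilon$. The number $\nu(\epsilon)$ is a partial sum, so it is not an integer.

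Suppose instead that there is no such projector near some $t\in D$. We claim that some local parabolic $e\in\mathcal Hom(V/K_f,K_f)$ has $\nu_t(e)\neq0$, where $\nu_t$ is the contribution of $t$ to $\nu$.

If not, $\nu_t$ extends to a continuous functional on all endomorphisms of $V$ over the punctured disc which vanishes on $\mathcal Hom(V/K_f,K_f)$. By residue duality, this functional is a formal parabolic Higgs field with polar part $\nu$ that preserves $K_f$. Its eigenvalues are distinct at $t$. So a polynomial in it is a formal parabolic projector onto $K_f$. The conditions defining such a projector are linear, so an algebraic one exists too, a contradiction.

The class of $(e,0)$ is supported at $t$ and has square zero. It lifts to the required nilpotent $\epsilon$. This proves (3.2).

**Step 4: conclusion.** By (3.2), $\mathcal N$ is coherent. Since $\mathbb P\to Y\times Y$ is projective, (a) follows.

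Over a field, (3.2) for $a\ll0$ says that $\mathcal N$ has no quotient supported on $\partial$. So it is the intermediate extension. Applying this to $-\nu$ and dualizing, we find that it is also the $!$-extension. Hence $\Delta_!\mathcal O_Z\cong\Delta_+\mathcal O_Z$.

Use the stratification of Lemma 2.1. Irrelevant strata contribute nothing to these direct images. Let $\mathcal S$ be a relevant stratum of codimension $c$, with stabilizers of dimension $e$. Its preimage in $T^*_\nu\mathcal B^d$ has dimension $(N-c)+(N+e)$. That space is irreducible of dimension $2N$ by §2.2. So $e\le c$, with equality for exactly one stratum.

Over $\mathcal S$, the nonempty fibres of $\Delta$ are affine spaces of dimension $e$. So on the image of $Z|_{\mathcal S}$, the $*$-restriction of $\Delta_!\mathcal O_Z$ is a rank one connection in degree $e-c$, and the $!$-restriction of $\Delta_+\mathcal O_Z$ is one in degree $c-e$. These are the support conditions that characterize the intermediate extension of a rank one connection on an irreducible variety. This proves (b). ∎

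## 4. Reduction modulo p

### 4.1. The Azumaya dictionary

In characteristic $p$ we use crystalline differential operators. A superscript $(1)$ denotes Frobenius twist. The $p$-curvature of $d+\nu_j$ has polar part
$$\tau_j=\nu_j^{(1)}-\mathrm{Car}(\nu_j),$$
where $\mathrm{Car}$ is the Cartier operator. In particular $\operatorname{res}\tau_j=(\operatorname{res}\nu_j)^p-\operatorname{res}\nu_j$. From now on $A,\mathcal C,\mathcal H$ refer to $(X^{(1)},D^{(1)},\tau)$.

We use the following facts from [BMR] and [BB, §3]. The twisted versions follow by trivializing the torsor locally.

**(D1)** On a smooth variety $Y$, the algebra $\mathcal D_\nu$ is Azumaya over $T^*_\tau Y^{(1)}$. So modules are sheaves on this space twisted by a gerbe. Their support is called the *$p$-support*.

**(D2)** For $f:Y_1\to Y_2$ consider
$$T^*_\tau Y_1^{(1)}\xleftarrow{\ i\ }Y_1^{(1)}\times_{Y_2^{(1)}}T^*_\tau Y_2^{(1)}\xrightarrow{\ \rho\ }T^*_\tau Y_2^{(1)} .$$
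The transfer bimodule identifies the two pulled-back gerbes, compatibly with composition and products. We have $Lf^*=i_*L\rho^*$ and $f_+=R\rho_*(Li^*(-)\otimes\Lambda_f)$ for a line bundle $\Lambda_f$. If $f$ is smooth, then $f_+[-\dim f]$ is right adjoint to $f^*$, so $\Lambda_f$ is the relative canonical bundle of $f^{(1)}$.

**(D3)** Given a lift $Y_1^{(1)}\to T^*_\tau Y_2^{(1)}$ of $f^{(1)}$, the twisted line bundles on $Y_1^{(1)}$ are the rank one $\nu$-twisted connections on $Y_1$ with the $p$-curvature prescribed by the lift.

By (D2) and smooth descent, a module on $\mathcal B$ is a twisted sheaf on $\mathcal H$. On the chart $Y$ it lives on the closed subscheme
$$\mathcal H_Y=Y^{(1)}\times_{\mathcal B^{(1)}}\mathcal H\subset T^*_\tau Y^{(1)} .$$

### 4.2. Spreading out

Finitely many varieties, coherent modules and maps in characteristic zero are defined over a finitely generated ring $R$, which we enlarge as needed. A *reduction* is a base change along $R\to k$, with $k$ algebraically closed of large characteristic. It is *good* if $\tau$ is admissible. For very generic $\nu$, the geometric generic points of $R/p$ are good for all large $p$.

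Generic freeness, applied to good filtrations, gives two rules.

**(R1)** Any finite number of kernels, images, Tor and Ext modules, and cohomology modules of projective direct images commute with all reductions.

**(R2)** The dimension of the $p$-support of a reduction equals that of the characteristic variety in characteristic zero.

Combine (R2) with Bernstein's inequality on a variety of dimension $n$. A coherent module is zero if its $p$-support has dimension less than $n$. It is simple and holonomic if its $p$-support is irreducible of dimension $n$, with generic length one as a twisted sheaf.

As a model of $M$ over $R$ we take degree zero connections satisfying the slope bound of §2.3. This has finite type, so it is smooth and quasi-projective after enlarging $R$.

**Lemma 4.1.** *At a good reduction, the $p$-curvature gives a map $M\to A$. Étale locally on $A$ there is a connection $E_0$ such that $\lambda\mapsto E_0\otimes_{\mathcal O_{\mathcal C}}\lambda$ is an isomorphism $\bar J\cong M$. The same holds in families of $(D,\nu)$.*

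*Proof.* The leading term of the $p$-curvature at $t\in D$ has the distinct eigenvalues $\tau_j(t)$. So near $D$ the connection is étale locally a sum of lines, with polar parts $\nu_j$. Hence the characteristic polynomial, which descends to $X^{(1)}$, lies in $A$. The spectral curve is integral, so the connection is irreducible and the slope bound is automatic.

Over $X^\circ$, Morita theory identifies connections with spectral curve $C_a$ with twisted rank one torsion-free sheaves on $C_a$ [Gr, §3]. Near $D_j$, apply (D3) to the $j$-th line after subtracting $\nu_j$. This extends the gerbe and the identification to all of $\mathcal C$.

The gerbe is trivial on each geometric fibre by Tsen's theorem, and trivializations are unobstructed because $H^2(C_a,\mathcal O)=0$. So it is trivial étale locally on $A$. A trivialization is a connection $E_0$. Its degree is divisible by $p$, by the residue formula. Twisting by a smooth point of $\mathcal C$ changes the degree by $p$, so we can make it zero. ∎

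Thus $\mathcal H$ is smooth at a good reduction, and $M$ is geometrically integral of dimension $2N$ for very generic $\nu$.

**Theorem 4.2** (Arinkin [Ar2, Theorem A, Lemma 6.1, Proposition 7.1]). *Take a family of integral projective curves of genus $N$ with planar singularities over a smooth base $A$ of characteristic zero. The Poincaré bundle extends to a maximal Cohen–Macaulay sheaf $\bar{\mathcal P}$ on $\bar J\times_A\bar J$, flat over each factor. It is invertible where either argument is a line bundle. Up to a line bundle from $A$,*
$$Rp_{23*}(p_{12}^*\bar{\mathcal P}\otimes p_{13}^*\bar{\mathcal P}^\vee)\cong\mathcal O_{\mathrm{diag}}[-N].$$

Apply this to the family of all integral spectral curves of degree $r$, for all divisors of degree $m$, and spread out. Spectral curves over $X^{(1)}$ belong to the reduction of this family along the composite of $R\to k$ with Frobenius. So Theorem 4.2 holds at all good reductions. In the same way, the locus $A^{sm}$ of smooth curves remains nonempty.

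### 4.3. The Hecke correspondence

When $D$ is reduced, let $\bar{\mathcal K}$ classify colength one inclusions $V'\subset V$ of parabolic bundles at any point of $X$. The quotient is a periodic chain $T_\bullet$ of length one sheaves at that point. Let $\mathcal T$ be the stack of such chains modulo scalars, and let $\sigma:\bar{\mathcal K}\to\mathcal T$ be the natural map.

Parabolic sheaves form a hereditary category, and $\operatorname{Hom}(T,V')=\operatorname{Ext}^1(V',T)=0$. So $(u,\sigma)$ is smooth, and $v$ is smooth and projective.

Near $t\in D$, with coordinate $z$, we have $\mathcal T=[\{y_1\cdots y_r=z\}/\mathbb G_m^{r-1}]$. The open part $\tilde X$ where at most one $y_j$ vanishes is $X$ with each $t$ replaced by $r$ points $o_{t,j}$. The line bundles $\mathcal O(o_{t,j})$ define a $G$-torsor, which pulls back to the ratio of the torsors of $V$ and $V'$. A point outside $\tilde X$ has a one-parameter stabilizer with character $\operatorname{res}_t(\tau_i-\tau_j)\ne0$. So $T^*_\tau\mathcal T^{(1)}$ lies over $\tilde X^{(1)}$. Spectral curves embed in it, with $D_j$ lying over the points $o_{t,j}$.

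For arbitrary $D$ we use only $\mathcal K$, with $\sigma=x$. In both cases let $\Sigma$ be the scheme of points of the Frobenius twist of the Hecke stack, together with twisted covectors satisfying
$$v^*\phi=u^*\phi'+\sigma^*\xi .$$

**Lemma 4.3.** *On $\Sigma$, the fields $\phi$ and $\phi'$ have the same spectral curve. Over $X^\circ$, the scheme $\Sigma$ classifies colength one inclusions $L'\subset L$, and $\xi$ is the support $s$ of $L/L'$. For reduced $D$ this also holds on all of $\bar{\mathcal K}$ over $A^{sm}$.*

*Proof.* Regluing $V$ and $V'$ at an auxiliary point gives tangent vectors killed by $d\sigma$. Pairing with them shows that $\phi'=\phi|_{V'}$. Over $X^\circ$, the converse and the equality $\xi=s$ are the usual local residue computation at $x$ [BB, §§4–5], which does not involve $D$.

Over $A^{sm}$, the scheme of inclusions is the smooth scheme $\mathcal H\times_A\mathcal C$, and it lies over $\tilde X$. It contains $\Sigma$ as a closed subscheme, and $\Sigma$ contains a dense open part of it. So they are equal. ∎

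Where $s$ is a smooth point of its curve, $\Sigma$ has the expected dimension $2N+1$, so the intersection defining it is Tor-independent. Write $\mu(L',s)=L'(s)$. For reduced $D$, modules $F$ on $\mathcal B$ and $U$ on $\mathcal T$, fact (D2) then gives over $A^{sm}$
$$v_+(u^*F\otimes\sigma^*U)=R\mu_*\bigl((F\boxtimes U)|^{L}_{\mathcal H\times_A\mathcal C}\otimes\omega_v\bigr).\tag{4.1}$$
Here $|^L$ is derived restriction.

## 5. One eigensheaf

In this section $D$ is a sum of distinct rational points over a field of characteristic zero, $\nu$ is generic, and $E$ is a point of $M$ over that field. We consider good reductions at which the spectral curve $C=C_{a}$ of $E$ is smooth. Write $C=C_0^{(1)}$ and $J^l=\operatorname{Pic}^lC$. This is a fibre of $T^*_\tau\mathcal B^{d_0+l,(1)}\to A$, where $d_0=-\delta\binom r2$.

### 5.1. Two degree computations

Let $\tilde E$ be the intermediate extension of $E|_{X^\circ}$ to a twisted module on $\mathcal T$. Near $o_{t,j}$, give $E$ the connection $\nabla-\nu_j$. There $\tilde E$ is the image of
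$$\mathcal D\otimes_{\mathcal D^{\log}}E\to\mathcal D\otimes_{\mathcal D^{\log}}E(t).$$
This description survives reduction. The $j$-th formal line contributes itself. On the other lines $z^p\partial_z^p$ is invertible, so they contribute no $p$-support over $t$.

Thus $\tilde E$ reduces to a twisted line bundle $\mathcal L_E$ on $C$. Under (D3) it corresponds to the rank one quotient $\ell_E$ of the pullback of $E$ to $C_0$ on which the $p$-curvature acts tautologically.

The bundle $E$ is the direct image of a line bundle on $X\times_{X^{(1)}}C$. Near $D$ this follows from the distinct eigenvalues. Away from $D$ it holds because $\mathcal D_X$ is locally free over $X\times_{X^{(1)}}T^*X^{(1)}$. This curve is a spectral curve in $\omega(D)^p$, its normalization is $C_0$, and the line bundle pulls back to $\ell_E$. Since $\deg E=0$, Riemann–Roch gives
$$\deg\ell_E=p\,\delta\tbinom r2.\tag{5.1}$$

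Next we compute $\omega_v$ at $L'=L(-s)\subset L$, omitting Frobenius twists from the notation. The relative tangent space is
$$\operatorname{Hom}(V',T)=\operatorname{Hom}_C(V^\sharp,L_s),\qquad V^\sharp=\sum_j\varpi^*V'_j(D_1+\dots+D_j).$$
The bundle $V^\sharp$ contains $\varpi^*V'$ with colength $r-j$ at each point of $D_j$. Also $(\det V')_x=(\det V)_x\otimes\omega_x$. Hence
$$\omega_v=L_s^{-r}\otimes(\det V)_x\otimes\omega_x\otimes\mathcal O\bigl(\textstyle\sum_j(r-j)D_j\bigr)_s .$$

Put $w=r(r-1)(1-g)$ and
$$\Theta(V)=\det R\Gamma(V)^{r}\otimes\det R\Gamma(\det V)^{-1}\otimes(\operatorname{gr}_1V)_{t_1}^{-w}.$$
Scalars act trivially on this line. Let $c\in D_1$ be the point over $t_1$. Then
$$\Theta(V')\otimes\Theta(V)^{-1}=L_s^{-r}\otimes(\det V)_x\otimes\mathcal O(wc)_s .$$
Therefore
$$\omega_v=\Theta(V')\otimes\Theta(V)^{-1}\otimes(\gamma\otimes\omega_C)_s,\tag{5.2}$$
where
$$\gamma=\omega_C^{-1}\otimes\varpi^*\omega\otimes\mathcal O\bigl(\textstyle\sum_j(r-j)D_j-wc\bigr).$$
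Its degree is
$$\deg\gamma=-(2N-2)+r(2g-2)+m\tbinom r2-w=-\delta\tbinom r2 .$$
By (5.1), **the rank one connection on $C_0$ corresponding to $\mathcal L_E\otimes\gamma$ has degree zero.**

### 5.2. Descent to the Jacobian

Let $l\ge2N+1$, and let $\alpha:C^l\to J^l$ be the Abel–Jacobi map. It is a finite flat map to $C^{(l)}$ followed by a projective bundle. Its fibres are Gorenstein of dimension $l-N$. They are reduced, because a general member of a very ample linear system is reduced.

The fibres are also connected. Indeed, $S_l$ permutes the components of a fibre transitively. The quotient of the fibre by $S_{l-2}$ is a projective bundle over $C^2$, so the stabilizer of a component is doubly transitive. It contains a transposition, since some point has two equal coordinates. So it is $S_l$.

It follows that
$$\alpha_*\mathcal O=\mathcal O,\qquad R^{l-N}\alpha_*\omega_{C^l}\cong\mathcal O.\tag{5.3}$$

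Iterate Lemma 4.3, starting from the point $\mathcal O_C$. This identifies the pullback under $\alpha$ of the gerbe on $J^l$ with the external power of the gerbe on $C$.

**Lemma 5.1.** *There is a twisted line bundle $\Pi_l(E)$ on $J^l$, unique up to isomorphism, with*
$$\alpha^*(\Pi_l(E)\otimes\Theta)\cong(\mathcal L_E\otimes\gamma)^{\boxtimes l}.$$
*For $\lambda\in J^0$ we have $\Pi_l(E\otimes\lambda)\cong\Pi_l(E)\otimes\bar{\mathcal P}_\lambda$.*

*Proof.* This is Deligne's argument from geometric class field theory. By (D3), the right side is the symmetric twisted connection $\ell^{\boxtimes l}$ on $C_0^l$, where $\deg\ell=0$. Because the degree is zero, the underlying line bundle descends to $\operatorname{Pic}^lC_0$.

Locally on the Jacobian, the connection is given by a symmetric one-form on the preimage. Such a form descends to $C_0^{(l)}$, and then along the projective bundle. The descended connection has the required $p$-curvature, since pullback of forms is injective. Uniqueness follows from (5.3). The last formula follows from $\alpha^*\bar{\mathcal P}_\lambda\cong\lambda^{\boxtimes l}$. ∎

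### 5.3. The Whittaker module

Consider the bundle $\bigoplus_{i=0}^{r-1}\omega(D)^{-i}$, with flags along $D$ opposite to its Harder–Narasimhan flag. Such flags are given by unipotent triangular matrices with entries in $H^0(\omega(D)^i|_D)$.

We have $H^1(\omega(D)^i(-D))=0$ for $i\ge2$. So the only invariants under unipotent automorphisms are the total residues of the $r-1$ entries next to the diagonal. The flags for which all of these are nonzero form a single orbit, with unipotent stabilizer modulo scalars. This orbit is a locally closed substack of $\mathcal B^{d_0}$ on which the torsor is trivial. Let $\mathcal W$ be the intermediate extension of its structure sheaf.

*At a good reduction, $\mathcal W$ is a twisted line bundle on the section $b\mapsto\mathcal O_{C_b}$ of $\mathcal H\to A$.* Indeed, $\mathcal W$ is supported where $H^0(V)\neq0$, and a degree zero torsion-free sheaf with a section on an integral curve is $\mathcal O_{C_b}$. Conversely, the flag of $\varpi_*\mathcal O_{C_b}$ is spanned by the polynomials $\prod_{i\le j}(\xi-\tau_i)$. Its invariants are, up to sign, partial sums of $\tau$, so it lies in the orbit. Thus the section is the twisted conormal bundle of the orbit, and the claim follows from (D2).

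### 5.4. Averaging

**Proposition 5.2.** *For $l\ge2N+2$ there are holonomic modules $Q_l$ on $\mathcal B^{d_0+l}$ and surjections*
$$H^0(\mathsf H'Q_l)\to E^\vee\boxtimes Q_{l+1}$$
*such that $Q_l$ reduces to $\Pi_l(E)$ at every good reduction with $C$ smooth.*

*Proof.* Put $\mathrm{Av}(F)=v_+(u^*F\otimes\sigma^*\tilde E)$. For $l=2N+1$ let $F_l=H^{l-N}(\mathrm{Av}^l\mathcal W)$.

By (4.1) and base change, the reduction of $\mathrm{Av}^l\mathcal W$ over $A^{sm}$ is the direct image, under the relative Abel–Jacobi map, of a complex in degrees $\le0$. The fibres have dimension $l-N$, and top cohomology commutes with base change. So (5.2), (5.3) and Lemma 5.1 give
$$F_l|_{J^l}\cong R^{l-N}\alpha_*(\alpha^*\Pi_l(E)\otimes\omega_{C^l})\cong\Pi_l(E).\tag{5.4}$$
The reduction of $F_l$ might have other components, or be thickened along $J^l$. One more step removes both problems.

Let $F$ be any holonomic module with $F|_{J^l}\cong\Pi_l(E)$, where $l\geq 2N+1$. In characteristic zero put
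$$B=H^0\bigl((x,v)_+(u^*F\otimes\sigma^*\tilde E)\bigr),\qquad F^+=H^1(\mathrm{pr}_+B),$$
where $\mathrm{pr}:X\times\mathcal B\to\mathcal B$. By adjunction, $B\to\mathcal O_X\boxtimes F^+$ is universal among maps to modules constant along $X$. Its image is constant along $X$, so it is onto.

On $X^\circ$ we have $B=E\otimes H^0(\mathsf H'F)$. This gives a map
$$H^0(\mathsf H'F)\to E^\vee\boxtimes F^+.\tag{5.5}$$
Since $E$ is absolutely irreducible, the image has the form $E^\vee\boxtimes F_1$. The previous surjectivity forces $F_1=F^+$. So (5.5) is onto.

Now reduce. By Lemma 4.3, the source of (5.5) is supported on pairs $(-s,L)$ with $s$ on the spectral curve of $L$. The target has support $(-C|_{X^\circ})\times\operatorname{supp}F^+$. So every $L$ in $\operatorname{supp}F^+$ has spectral curve $C$.

Over $A^{sm}$, Tor-independence shows that the source is killed by the equation of the spectral curve. For $s\in C$ this equation reads $\sum_i f_i(s)y_i(L)$. Here the $y_i$ are affine coordinates on $A$ centred at $a$, and the $f_i$ are linearly independent functions. Since $E^\vee$ is torsion-free on its spectral curve, each $y_i$ kills $F^+$. Hence $F^+=F^+|_{J^{l+1}}$.

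Over $A^{sm}$ the map $\Sigma\to X^{(1)}\times\mathcal H$ is finite, so the direct image defining $B$ has no positive cohomology there. Thus $F^+=H^1(\mathrm{Av}F)$ over $A^{sm}$. By (4.1) and (5.2),
$$F^+\cong R^1\mu_*(\mu^*\Pi_{l+1}(E)\otimes\omega_C)\cong\Pi_{l+1}(E).$$
Take $Q_{2N+2}=F_{2N+1}^+$ and $Q_{l+1}=Q_l^+$. ∎

## 6. The kernel for very generic types

Let $\nu$ be very generic over an algebraically closed field $K$ of characteristic zero. The divisor $D$ is now arbitrary.

Ordered divisors $t_1+\dots+t_m$ with a formal type form a vector bundle over $X^m$. Choose a smooth curve mapping to it and passing through $(D,\nu)$, whose general member has reduced divisor and nonconstant resonance numbers. Let $T$ be the spectrum of its local ring at the given point. Both points of $T$ are very generic. The relative moduli space $M_T$ is smooth over $T$ and integral.

When spreading out, we replace $T$ by an affine neighbourhood. After reduction, we restrict to the dense open part where $\tau$ is admissible. The spaces $A$, $\mathcal H$ and $Y$ are taken relative to $T$.

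Apply Proposition 5.2 to the generic point of $M_T$. For $d=d_0+l$, extend $Q_l$ to a coherent module $P^0$ on $M_T\times_T\mathcal B^d_T$ without $\mathcal O_{M_T}$-torsion. On the chart put $\mathcal D=\mathcal O_{M_T}\otimes_{\mathcal O_T}\mathbf D$ and define
$$P_d=\mathcal Ext^n_{\mathcal D^{op}}\bigl(\mathcal Ext^n_{\mathcal D}(P^0,\mathcal D),\mathcal D\bigr).$$
This operation commutes with smooth pullback, so $P_d$ is a coherent module on the stack. Its generic fibre is $Q_l$, because $Q_l$ is holonomic.

**Proposition 6.1.** *The reduction of $P_d$ is a twisted sheaf on $\mathcal Y=M_T\times_A\mathcal H$. Étale locally on $A$ it is $\bar{\mathcal P}\otimes(\Lambda_1\boxtimes\Lambda_2)$, for a line bundle $\Lambda_1$ on $M_T$ and a twisted line bundle $\Lambda_2$ on $\mathcal H$.*

*Proof.* The scheme $\mathcal Y$ is a local complete intersection, flat over $A$, with integral fibres and smooth generic fibre. So it is normal and integral.

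By generic freeness, $P^0$ is flat over $M_T$ outside a divisor. It has no torsion along that divisor, and by (R1) neither does its reduction. So the reduction embeds in its generic fibre over $M_T$. By Proposition 5.2, it is therefore a twisted torsion-free sheaf of rank one on $\mathcal Y$. On the chart, $\mathcal Y$ has codimension $n$. By (R1) and Morita equivalence, the reduction of $P_d$ is the reflexive hull of this sheaf.

Use Lemma 4.1 to identify $\mathcal Y$ locally with $\bar J\times_A\bar J$. Over the generic point $\eta$ of the base, $P_d\otimes\bar{\mathcal P}^{-1}$ is a twisted line bundle on $J_\eta\times J_\eta$. By Lemma 5.1, its restriction over the geometric generic point of the first factor is $\Pi_l(E_0)$, which is defined over $\bar\eta$. By the see-saw theorem it has the form $\Lambda_1\boxtimes\Lambda_2$.

Both factors extend over $A$, because $\bar J$ is smooth. So $P_d$ and $\bar{\mathcal P}\otimes(\Lambda_1\boxtimes\Lambda_2)$ are reflexive of rank one and agree over $\eta$. They differ by a vertical Weil divisor. Since the fibres are integral, this divisor comes from $A$, and we absorb it into $\Lambda_1$. ∎

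**Corollary 6.2.** *The complexes $P_d$, $\mathsf HP_d$ and $\mathsf H'P_d$ are modules in degree $0$, flat over $M_T$, with absolutely simple holonomic fibres.*

*Proof.* Let $E$ be any field-valued point of $M_T$. Spread it out and take a good reduction. The derived fibre $P_{d,E}$ becomes a twisted sheaf on an integral fibre $\bar J_a$, invertible on the open set of line bundles. By §4.2, $P_{d,E}$ is a simple holonomic module in degree $0$.

By Lemma 4.3, the reductions of $\mathsf HP_{d,E}$ and $\mathsf H'P_{d,E}$ are supported on the irreducible sets $(\pm C_a|_{X^\circ})\times\bar J_a$. Where $s$ is a smooth point and $L$ is invertible, (D2) shows that they are twisted line bundles in degree $0$. By §4.2, their cohomology in degree $0$ is simple and holonomic, and their other cohomology vanishes.

Finally, a bounded coherent complex with all derived fibres in degree $0$ is a flat module. The fibres bound its Tor-amplitude below. Its top cohomology has a nonzero fibre at a generic point of its support in $M_T$, which bounds it above. ∎

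**Lemma 6.3.** *Let $F_1,F_2$ be coherent families of modules over a regular integral noetherian scheme, flat with simple fibres. If their generic fibres are isomorphic, then $F_1\cong F_2\otimes\Lambda$ for a line bundle $\Lambda$ on the base.*

*Proof.* By coherence, the generic isomorphism extends outside a divisor. At the generic point of a component of this divisor, multiply it by a power of a uniformizer so that it is regular and nonzero on the fibre. It is then an isomorphism on the fibre, by simplicity. Its cokernel is killed by a power of the uniformizer, so it vanishes. After a twist we thus have an isomorphism outside codimension two. It extends, because flat modules over a normal base satisfy Hartogs' theorem. ∎

At the generic point, Proposition 5.2 and adjunction (2.1) give nonzero maps
$$\mathsf H'Q_l\to E^\vee\boxtimes Q_{l+1},\qquad E\boxtimes Q_l\to\mathsf HQ_{l+1}.$$
They are isomorphisms by simplicity. Apply Lemma 6.3, twist the $P_d$ successively by line bundles, and restrict to the closed point of $T$. For all $d\geq d_1:=d_0+2N+2$ we obtain modules on $M\times\mathcal B^d$ with two properties.

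**(P1)** $P_d$ is flat over $M$ with nonzero holonomic fibres.

**(P2)** $\mathsf HP_{d+1}\cong\mathcal E\boxtimes_M P_d$ and $\mathsf H'P_d\cong\mathcal E^\vee\boxtimes_M P_{d+1}\otimes\Lambda_d$, for line bundles $\Lambda_d$ on $M$.

## 7. Proof of the equivalence

### 7.1. A criterion

Let $\nu$ be any generic type over $K$, and suppose given coherent modules satisfying (P1) and (P2).

**Lemma 7.1.** *Let $E\ne E'$ be points of $M(K)$. If modules $F_d,F_{d+1}$ satisfy $\mathsf HF_{d+1}\cong E\boxtimes F_d$, then $R\mathrm{Hom}(P_{d,E'},F_d)=0$.*

*Proof.* Put $R_i=R\mathrm{Hom}(P_{i,E'},F_i)$. By (2.1) and (P2), every connection $U$ on $X^\circ$ satisfies
$$R\mathrm{Hom}(U,E)\otimes R_d\cong R\mathrm{Hom}(U,E')\otimes R_{d+1}.$$
Let $a,b\in[0,\infty]$ be the lowest degrees in which $R_d$ and $R_{d+1}$ are nonzero. The connections $E,E'$ are irreducible and non-isomorphic on $X^\circ$. So $U=E$ gives $a\geq b+1$, and $U=E'$ gives $b\ge a+1$. Hence both are infinite. ∎

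Fix $d$. Write $\Phi=\Phi_d$ and $\Phi_Y=\pi^*\Phi$, and let $P$ be the pullback of $P_d$ to $M\times Y$. A superscript $R$ denotes a right adjoint. Choose a smooth projective compactification $j:M\to\bar M$ whose boundary is a divisor. Consider the following condition.

**(P3)** $j_*P$ is coherent over $\mathcal O_{\bar M}\otimes\mathbf D$.

Under (P3), the functor $\Phi_Y\circ j^*$ has a coherent kernel on the projective variety $\bar M$. Serre duality then gives
$$\Phi_Y^R(B)=R\mathcal Hom_{\mathcal O_M\otimes\mathbf D}(P,\omega_M\otimes B)[2N].\tag{7.1}$$
Here we use that local equations of the boundary act invertibly on $j_*P$. In particular $\Phi_Y^R$ is continuous. The complex of bimodules
$$\mathcal G=\Phi_Y\Phi_Y^R(\mathbf D)$$
is bounded and coherent, being a direct image from $\bar M$.

Since $\Phi_Y^R=\Phi^R\pi_*$, the counit of $\Phi$ gives a map $\varepsilon:\mathcal G\to\pi^*\pi_*\mathbf D$. Our last condition is the following.

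**(P4)** $\varepsilon$ is an isomorphism.

**Proposition 7.2.** *Conditions (P1)–(P4) imply that $\Phi$ is an equivalence.*

*Proof.* By continuity and (P4), the counit $\Phi\Phi^R\to\mathrm{id}$ is an isomorphism on every object $\pi_*B$. By Lemma 2.1 it is an isomorphism on all objects, and $\Phi^R$ is continuous.

It remains to check the unit on residue fields. After extending $K$, it suffices to treat the skyscraper $\mathcal O_E$ of a rational point. Let $C_E$ be the cone of $\mathcal O_E\to\Phi^R\Phi\mathcal O_E$. Then $\Phi(C_E)=0$, because the counit is invertible.

By Lemma 7.1, applied over all field extensions, the fibres of $C_E$ away from $E$ vanish. So its cohomology sheaves are unions of finite length sheaves at $E$. By (P1), $\Phi$ is exact and faithful on such sheaves. Hence $C_E=0$. ∎

### 7.2. Very generic types

We verify (P3) and (P4) for the modules of §6.

Choose a coherent extension $\bar P\subset j_*P$ of $P$. Its reduction has no torsion along the boundary. So its support is the closure of $M\times_A\mathcal H_Y$ in $\bar M\times T^*_\tau Y^{(1)}$. This set is already closed, because $M\to A$ is proper by Lemma 4.1. Thus the restriction of $\bar P$ to the boundary vanishes modulo $p$, and hence in characteristic zero. So $\bar P=j_*P$, which is (P3).

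By (P3) and (R1), the formation of $\mathcal G$ commutes with reduction. Work étale locally on $A$. By Proposition 6.1, (7.1) and duality, $\Phi^R_Y(\mathbf D)$ reduces to
$$\bar{\mathcal P}^\vee\otimes\Lambda_1^{-1}\otimes\omega_{M/A}\,[2N-n],$$
up to a twisted line bundle from $\mathcal H_Y$. The bundle $\omega_{M/A}$ comes from $A$, since it is trivial on the generic fibre and all fibres are integral.

By Theorem 4.2, $\mathcal G$ therefore reduces to a twisted line bundle on $\mathcal H_Y\times_{\mathcal H}\mathcal H_Y$, placed in degree $n-N$. This variety is irreducible of dimension $2n$. So $\mathcal G$ is a simple holonomic module in degree $n-N$.

By (3.1) and Proposition 3.1(b), so is $\pi^*\pi_*\mathbf D$. The map $\varepsilon$ is nonzero, because its composite with $\pi^*\pi_*\mathbf D\to\mathbf D$ is adjoint to the identity of $\Phi_Y^R\mathbf D\ne0$. This proves (P4). So $\Phi_d$ is an equivalence for $d\ge d_1$.

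To reach all degrees, let $\kappa(V)=V(x_0)$. This map commutes with the Hecke functors. At the geometric generic point $E$ of $M$, Lemma 7.1 shows that $\Phi_{d_1}^{-1}(\kappa^*P_{d_1+r,E})$ is supported at $E$. The module $\kappa^*P_{d_1+r,E}$ is simple, and $\Phi_{d_1}$ is exact and faithful on sheaves supported at $E$. So this object is $\mathcal O_E$.

The resulting isomorphism of simple modules exists already over the function field, since Hom commutes with field extension. Lemma 6.3 gives
$$\kappa^*P_{d_1+r}\cong P_{d_1}\otimes\Lambda.\tag{7.2}$$
Keep $P_{d_1},\dots,P_{d_1+r}$, and define all other $P_d$ by this periodicity. Theorem 1.1 follows for very generic $\nu$, with simple fibres $P_{d,E}$.

### 7.3. All generic types

Let $\nu$ be generic over $\mathbb C$. Let $K$ be an algebraic closure of the function field of $\mathfrak T$. The tautological type over $K$ is very generic.

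Spread out $\bar M$, the modules $P_{d_1},\dots,P_{d_1+r}$, and the isomorphisms in (P2) and (7.2), over an affine variety $T'$ étale over $\mathfrak T$. After shrinking $T'$, conditions (P1)–(P4) hold at every closed point with generic formal type:

- **(P1).** By generic freeness and noetherian induction, the locus in $M_{T'}$ where the derived fibre is a nonzero holonomic module in degree $0$ is constructible. It contains the generic fibre over $T'$, so we may remove the image of its complement.
- **(P2).** The isomorphisms specialize, since Hecke functors commute with derived base change.
- **(P3).** This says that boundary equations act invertibly on a coherent module, which spreads out.
- **(P4).** The source and target of $\varepsilon$ commute with derived base change. By Proposition 3.1(a), its cone is bounded and coherent after tensoring with $\mathcal O'$. The cone vanishes over $K$, so its cohomology is killed by one nonzero function on $T'$.

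The image of $T'$ contains a dense open subset of $\mathfrak T$, and hence an integer shift of $\nu$. Proposition 7.2 and periodicity prove the theorem for that shift. By §2.1 it holds for $\nu$. An equivalence preserves compact objects, so Lemma 2.1 gives the statement about coherent complexes. This proves Theorem 1.1. ∎

### 7.4. Proof of Corollary 1.2

The modules $P_{d,E}$ form the eigensheaf of $E$.

Choose $y\in Y$ general in a component of the support of $P_{d,E}$. Let $\delta_V$ be the direct image of $\mathbb C$ from the corresponding point $V$ of $\mathcal U$. This point is relevant, so its stabilizer is unipotent and $R\mathrm{Hom}(\delta_V,\delta_V)=\mathbb C$.

The complex $\delta_V$ is bounded and holonomic, so $\Xi=\Phi_d^{-1}\delta_V$ is perfect. By the choice of $y$, the complex
$$R\mathrm{Hom}(\mathcal O_E,\Xi)=R\mathrm{Hom}(P_{d,E},\delta_V)$$
is nonzero and lies in a single degree. So $\Xi$ has nonzero rank at $E$. The variety $M$ is connected: this holds for very generic types by Lemma 4.1, hence on an open subset of $\mathfrak T$, hence for $\nu$ by an integer shift.

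The trace now splits $\mathcal O_M\to\Xi^\vee\otimes\Xi$. So $R\Gamma(M,\mathcal O)$ is a nonzero summand of $R\mathrm{Hom}(\Xi,\Xi)=\mathbb C$. ∎
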